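\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\tw}{\mathsf t}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\spt}{Spt}

\title[Sharp intermittency thresholds]{Sharp intermittency thresholds for lower dimensional dissipation in incompressible fluids}
\author{Claude}
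\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
De Rosa and Isett proved that an Euler flow whose dissipation is lower dimensional, in a Lagrangian Minkowski sense, obeys the $\beta$-model bound on its structure function exponents. We determine what follows from the space--time Hausdorff codimension $\kappa$ of the dissipation alone. For $\kappa\ge1$ the $\beta$-model bound holds with no Lagrangian hypothesis. For $0<\kappa<1$ it is false, and the optimal bound is $\zeta_p\le 1+(p-3)\frac{1-\kappa}{3-\kappa}$. Both bounds improve the one of De Rosa, Drivas, Inversi and Isett for all $3<p<\infty$. We also prove the $\beta$-model bound in every codimension for a Lagrangian Hausdorff dimension.

Optimality comes from a new construction. For each $h\in[0,\frac13)$ it gives a non-conservative $C^h$ solution with $\zeta_p=1+h(p-3)$ for all $p\geq3$, smooth outside a set of times of dimension $\frac{2h}{1-h}$. This also proves a conjecture of De Rosa and Haffter.
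\end{abstract}

\maketitle

\noindent\textbf{MSC (2020):} 35Q31 - 35D30 - 76F02 - 28A80.

\section{Introduction}

We study weak solutions of the incompressible Euler equations
\begin{equation}\label{E}
\partial_t v+\dv(v\otimes v)+\nabla q=0,\qquad \dv v=0
\end{equation}
on $\T^d\times(0,T)$, where $d\ge2$ and $\T^d=\R^d/(2\pi\Z)^d$. When $v\in L^3_{x,t}$, the balance
\begin{equation}\label{balance}
\partial_t\frac{|v|^2}2+\dv\Big(\Big(\frac{|v|^2}2+q\Big)v\Big)=-D
\end{equation}
defines the Duchon--Robert distribution $D$. It vanishes if $v\in L^3_tB^\theta_{3,\infty}$ with $\theta>\frac13$ \cite{CET,DR}, and the exponent $\frac13$ cannot be lowered \cite{Is18,GR}. This paper concerns the corresponding threshold when $D$ lives on a small set.

\subsection{Theoretical background and main physical result}
Let $\zeta_p$ be the supremum of $p\theta$ over all $\theta$ such that $v\in L^p_tB^\theta_{p,\infty}$. Kolmogorov's theory predicts $\zeta_p=p/3$. The $\beta$-model of Frisch, Sulem and Nelkin \cite{FSN} lets the cascade concentrate in codimension $\kappa$, and predicts instead that $\zeta_p/p$ equals
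\begin{equation}\label{thetaL}
\theta_p^L(\kappa):=\frac13-\kappa\,\frac{p-3}{3p}.
\end{equation}
De Rosa and Isett \cite[Theorem 2.10]{DI} turned this prediction into an upper bound for $p\ge3$. They assume that $D\neq0$ and that $\spt D$ has Minkowski codimension $\kappa$ with respect to cylinders carried by an approximation of the flow. Their hypothesis thus restricts both the size of the set and the way it moves, and they leave Hausdorff notions of dimension to future work.

It is natural to ask whether \eqref{thetaL} follows from size alone and, if not, what does. Set
\begin{equation}\label{thetaE}
h(\kappa):=\begin{cases}\frac{1-\kappa}{3-\kappa}&\text{if }0\le\kappa\le1,\\[3pt] \frac{1-\kappa}{3}&\text{if }\kappa\ge1,\end{cases}
\qquad\quad \theta^E_p(\kappa):=\frac1p+\Big(1-\frac3p\Big)h(\kappa).
\end{equation}
For $p>3$ we have $\theta^E_p=\theta^L_p$ if $\kappa\ge1$, and $\theta_p^E>\theta_p^L$ if $0<\kappa<1$.

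\begin{theorem}[Rough statement]
If $D$ is nontrivial and supported on a space--time set of Hausdorff codimension $\kappa$, then $\zeta_p\le1+(p-3)h(\kappa)$ for all $p\ge3$. For each $\kappa\in(0,1]$, there is a solution for which equality holds for all $p\geq3$ at once.
\end{theorem}

\subsection{Comparison with the existing literature}
The best previous bound in terms of Hausdorff dimension is due to De Rosa, Drivas, Inversi and Isett \cite{DDII}; see also \cite{DDI} and the notes \cite{Dr}. It extends the Eulerian Minkowski result \cite[Theorem 2.7]{DI}, and excludes dissipation in codimension $\kappa$ when
\begin{equation}\label{old}
\frac{2\theta}{1-\theta}>1-\kappa\,\frac{p-3}p .
\end{equation}
This threshold agrees with ours for $p=\infty$ and $\kappa\le1$. For $3<p<\infty$ and $0<\kappa<\frac p{p-3}$ ours is strictly lower. (For $\kappa\le 1$ this is the strict concavity of $h$.) In codimension one, for instance, \eqref{old} gives $\zeta_p\le\frac{3p}{2p+3}$, while we obtain the optimal bound $\zeta_p\le1$.

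On the flexible side, De Rosa and Haffter \cite{DH} showed that the singular times of a non-conservative $C^h$ solution have dimension at least $\frac{2h}{1-h}$, and conjectured that this value is attained. Using the time localization of \cite{BCV}, they came arbitrarily close to $\frac12+\frac h{1-h}$; see also \cite{BHP}. Cheskidov and Luo \cite{CL} obtain sets of singular times of arbitrarily small dimension, but for unbounded solutions. The spatially intermittent solutions of Novack and Vicol \cite{NV} have $\zeta_p\ge1$, without a bound on the dimension of $\spt D$.

Our rigidity proof starts from an energy identity of \cite{DDII}. The new point is a stopping time argument that controls the large scale velocity near the dissipation set. Cylinders adapted to a mollified flow appear in \cite{Y,DI}.

Our construction borrows three ideas. Gluing exact solutions comes from \cite{Is18,BDSV}. The repeated use of waves with disjoint time supports comes from Giri and Radu \cite{GR}. Nonlinear WKB expansions in which the phase has to be corrected were studied by Cheverry \cite{Ch}. The new point is to make each wave an almost exact solution during its whole life, so that a significant error arises only while it is switched on or off. This avoids the loss, present in \cite{DH}, caused by compressing the Reynolds stress into short time intervals.

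Two questions remain open. We do not prove optimality for $\kappa>1$. Also, in our examples $D$ is a distribution with no sign, as \cite{DI} allows, and we do not know whether the thresholds are optimal under the additional constraint $D\ge0$. To our knowledge, H\"older solutions with that constraint are known only for exponents below $\frac17$ \cite{DK}.

\section{Precise statements}

We say that $D$ \emph{does not charge} a set $A\subset\T^d\times(0,T)$ if both of the following hold:
\begin{itemize}
\item if $\spt D\subset A$, then $D=0$;
\item if $D$ is a signed Radon measure and $A$ is Borel, then $|D|(A)=0$.
\end{itemize}
We write $v_r$ for the spatial mollification of $v$ with a fixed standard kernel supported in $B_r$.

\subsection{Eulerian and Lagrangian thresholds}

\begin{theorem}[Eulerian intermittency]\label{t:E}
Let $p\in[3,\infty]$, $\theta\in(0,1)$, $\kappa\in[0,d+1]$, and let $v\in L^p_tB^\theta_{p,\infty}$ solve \eqref{E}. If $\theta>\theta^E_p(\kappa)$, then $D$ does not charge any set $A$ with $\dim_{\mathcal H}A\le d+1-\kappa$.
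\end{theorem}

The $\beta$-model exponent is recovered for every $\kappa$ by covering with cylinders that follow the flow. Unlike in \cite[Definition 2.9]{DI}, their radii may differ.

\begin{definition}
Let $\kappa\ge0$. A \emph{Lagrangian cylinder} of radius $r$ is a set
\[
\{(y,s):|s-t_0|<\tau,\ |y-X(s)|<r\},\qquad \tau=r^{\frac{2+\kappa}3},
\]
where $X$ is an integral curve of $v_r$. A set is \emph{$\kappa$-null} if, for every $\sigma>0$, it can be covered by countably many such cylinders with $r_i<\sigma$ and $\sum_i\tau_ir_i^{d-\kappa}<\sigma$.
\end{definition}

\begin{theorem}[Lagrangian intermittency]\label{t:L}
Let $p,\theta,\kappa,v$ be as in Theorem \ref{t:E}. If $\theta>\theta^L_p(\kappa)$, then $D$ does not charge any $\kappa$-null set.
\end{theorem}

Both theorems follow from one covering criterion, which also yields the theorem of \cite{DI} (Remark \ref{r:DI}).

\subsection{Time intermittency and optimality}

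\begin{theorem}\label{t:C}
Let $d\ge2$ and $h\in[0,\frac13)$. There are a weak solution $v\in C^h(\T^d\times[0,T])$ of \eqref{E} and a compact set $\Sigma\subset(0,T)$ such that:
\begin{enumerate}
\item[(i)] $v$ is a nonzero shear flow near $t=0$ and vanishes near $t=T$, so that $D\ne0$;
\item[(ii)] $v$ is smooth outside $\T^d\times\Sigma$, and $\dim_{\mathcal H}\Sigma=\overline{\dim}_{\mathcal M}\Sigma=\frac{2h}{1-h}$;
\item[(iii)] $v\in L^p_tC^\theta_x$ whenever $1\le p<\infty$ and $0<\theta<h+\frac{1-3h}p$.
\end{enumerate}
\end{theorem}

Parts (i) and (ii) prove \cite[Conjecture 1.2]{DH}. By (iii) and Theorem \ref{t:E}, these solutions have $\zeta_p=1+h(p-3)$ for all $p\ge3$.

\begin{corollary}[Optimality]\label{c:sharp}
Let $p\in[3,\infty]$.
\begin{enumerate}
\item[(a)] If $0<\kappa\le1$ and $0<\theta<\theta^E_p(\kappa)$, there is a solution in $L^p_tB^\theta_{p,\infty}$ with $D\ne0$ and $\dim_{\mathcal H}\spt D=d+1-\kappa$.
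\item[(b)] If $0<\kappa<1$ and $0<\theta<\theta^L_p(\kappa)$, there is a solution in $L^p_tB^\theta_{p,\infty}$ with $D\neq0$ for which $\spt D$ is $\kappa$-null and satisfies the dimensional hypothesis of \cite[Theorem 2.10]{DI} with $\gamma=d-\kappa$.
\end{enumerate}
\end{corollary}

\subsection{Intermittency in the vanishing viscosity limit}

\begin{corollary}\label{c:visc}
Let $v^\nu$ be smooth Navier--Stokes solutions on $\T^d\times(0,T)$ with viscosity $\nu\to0$, and let $\nu|\nabla v^\nu|^2\rightharpoonup\mathcal E$ as measures. Suppose that $\mathcal E(A)>0$ for a Borel set $A\subset\T^d\times(0,T)$ with $\dim_{\mathcal H}A\le d+1-\kappa$. Then $\|v^\nu\|_{L^p_tB^\theta_{p,\infty}}\to\infty$ for all $p\in(3,\infty]$ and all $\theta\in(0,1)$ with $\theta>\theta^E_p(\kappa)$.
\end{corollary}

\section{Notations and main tools}

\subsection{Mollification and the energy identity}
Let $v\in L^p_tB^\theta_{p,\infty}$ solve \eqref{E}, with $3<p<\infty$ and $0<\theta\le\frac13$. The pressure satisfies $\|q(t)\|_{B^{2\theta}_{p/2,\infty}}\lesssim\|v(t)\|^2_{B^\theta_{p,\infty}}$ \cite{CDF}. Hence, for $r\le1$, the function
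\[
G_r(x,t):=\Big(\fint_{B_{4r}}|v(x+y,t)-v(x,t)|^p\,dy\Big)^{\frac1p}+\Big(\fint_{B_{4r}}|q(x+y,t)-q(x,t)|^{\frac p2}\,dy\Big)^{\frac1p}
\]
obeys
\begin{equation}\label{G}
\|G_r\|_{L^p_{x,t}}\lesssim r^\theta .
\end{equation}
Put $R_\ell=v_\ell\otimes v_\ell-(v\otimes v)_\ell$, so that
\begin{equation}\label{moll}
(\partial_t+v_\ell\cdot\nabla)v_\ell=\dv R_\ell-\nabla q_\ell .
\end{equation}
In particular $v_\ell$ is bounded, and absolutely continuous in time. Subtracting the constants $v(x)$ and $q(x)$ inside the convolutions, we get for $\ell\in[r/4,r]$ and $|x'-x|<2r$
\begin{equation}\label{point}
\begin{aligned}
|v_\ell(x')-v(x)|+r|\nabla v_\ell(x')|&\lesssim G_r(x),\\
|q_\ell(x')-q(x)|+r|\nabla q_\ell(x')|+r|\nabla R_\ell(x')|&\lesssim G_r(x)^2 .
\end{aligned}
\end{equation}
With $v'=v-v_r$, the identity of \cite[Proposition 1.3]{DDII} reads
\[
-D=(\partial_t+v_r\cdot\nabla)\frac{|v'|^2}2+\dv\Big(\Big(\frac{|v'|^2}2+q-q_r\Big)v'\Big)+v'\cdot\dv R_r+v'\otimes v':\nabla v_r .
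\]
By \eqref{balance}, $D$ acts on compactly supported Lipschitz functions $\phi$. For these, \eqref{point} gives
\begin{equation}\label{test}
|\langle D,\phi\rangle|\lesssim\iint G_r^2\,|(\partial_t+v_r\cdot\nabla)\phi|+G_r^3\Big(|\nabla\phi|+\frac{|\phi|}r\Big).
\end{equation}

\subsection{Smooth flows in two dimensions}
Here and in Section \ref{s:constr}, velocity fields on $\T^2$ are smooth in space, divergence free and of zero mean. We write $u=\nabla^\perp\psi_u$ and $\omega_u=\curl u=\Delta\psi_u$, where $\psi_u$ has zero mean. The operator $\Delta^{-1}$ and all multipliers of order zero annihilate constants. We say that $u$ is a \emph{solution with force $f$} if $\partial_t\omega_u+u\cdot\nabla\omega_u=\Delta f$, where $f$ has zero mean. Smooth data generate global smooth unforced solutions. Set
\[
\|F\|_{k,\lambda}:=\max_{|m|\le k}\lambda^{-|m|}\|\partial^mF\|_\infty .
\]

\begin{lemma}\label{l:basic}
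Let $\lambda\ge2$, and let $\cT$ be a Fourier multiplier with a smooth $0$-homogeneous symbol.
\begin{enumerate}
\item[(a)] $\|\cT F\|_{k,\lambda}\lesssim\log\lambda\,\|F\|_{k+1,\lambda}$ and $\|[u\cdot\nabla,\cT]F\|_{k,\lambda}\lesssim\log\lambda\,\|\nabla u\|_{k,\lambda}\|F\|_{k+1,\lambda}$.
\item[(b)] For $k\ge1$,
\[
\|F(t)\|_{k,\lambda}\le e^{C_k\int_0^t\|\nabla u\|_{k-1,\lambda}}\Big(\|F(0)\|_{k,\lambda}+\int_0^t\|(\partial_t+u\cdot\nabla)F\|_{k,\lambda}\Big).
\]
\item[(c)] If $u$ is an unforced solution and $\|\omega_u(0)\|_{k,\lambda}\le\Gamma$ with $k\ge1$, then $\|\omega_u(t)\|_{k,\lambda}\le2\Gamma$ for $0\le t\le c_k/(\Gamma\log\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\cT=\sum_{j\ge0}K_j*$, where $K_j=4^jK(2^j\cdot)$ and $K$ is a Schwartz function of zero mean. Then $|K_j*F|\lesssim\min\{\|F\|_\infty,2^{-j}\|\nabla F\|_\infty\}$. The commutator of $u\cdot\nabla$ with $K_j*$ equals
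\[
\int K_j(z)\,(u(x)-u(x-z))\cdot\nabla F(x-z)\,dz=\int\nabla K_j(z)\cdot(u(x)-u(x-z))\,F(x-z)\,dz,
\]
so it obeys the same bound multiplied by $\|\nabla u\|_\infty$. Summing in $j$ and using the Leibniz rule gives (a). For (b), differentiate the transport equation and apply Gr\"onwall's inequality. Part (c) follows from (a), (b) and a continuity argument.
\end{proof}

Since $\Delta u=\nabla^\perp\omega_u$, for every function $\psi$ we have
\begin{equation}\label{lin}
(\partial_t+u\cdot\nabla)\Delta\psi+\nabla^\perp\psi\cdot\nabla\omega_u=\Delta(\partial_t+u\cdot\nabla)\psi-2\partial_i\partial_k(\psi\,\partial_iu_k).
\end{equation}
Given $h\in[0,\frac13)$, define the time scale
\[
\tw(\lambda):=\lambda^{h-1}(\log\lambda)^{-3}.
\]

\begin{lemma}[Stability]\label{l:stab}
Fix $C_0,M>0$ and let $\lambda$ be large. On an interval $[t_0,t_1]$ of length at most $2\tw(\lambda)$, let $u$ be an unforced solution and $v$ a solution with force $f$. Suppose that $\|\omega_u\|_{2,\lambda},\|\omega_v\|_{2,\lambda}\le C_0\lambda^{1-h}$. Then on this interval
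\[
\|\psi_{v-u}\|_\infty\le2\|\psi_{v-u}(t_0)\|_\infty+2\int_{t_0}^{t_1}\|f\|_\infty\,dt+\lambda^{-M}.
\]
\end{lemma}

\begin{proof}
Let $\psi=\psi_{v-u}$ and $\bar u=(u+v)/2$. Subtracting the two equations and using \eqref{lin},
\[
(\partial_t+\bar u\cdot\nabla)\psi=2\Delta^{-1}\partial_i\partial_k(\psi\,\partial_i\bar u_k)+f .
\]
Apply Lemma \ref{l:basic}(a) with $\lambda^{M+4}$ in place of $\lambda$. It bounds the first term on the right by a constant times $\lambda^{1-h}(\log\lambda)^2\|\psi\|_\infty+\lambda^{-M}$. Gr\"onwall's inequality concludes the proof.
\end{proof}

\section{Intermittency from lower dimensional dissipation}\label{s:rigid}

If $\theta>\frac13$ then $D=0$, which covers the cases $p=3$ and $\kappa=0$. If $p=\infty$ we may replace it by a large finite exponent. So assume $3<p<\infty$ and $\theta\le\frac13$. In this section $h$ is a real number such that
\begin{equation}\label{eps0}
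\eps_0:=\theta p-1-h(p-3)>0 .
\end{equation}
In particular $h<\frac13$.

\subsection{Good cylinders}
Let $M\geq1$ be a large parameter, on which implicit constants will not depend. For $j\ge0$ set
\[
r_j=2^{-j},\qquad U_j=Mr_j^h,\qquad \tau_j=r_j/U_j,\qquad w_j=v_{r_j}.
\]
For $z=(x,t)$ in a fixed compact subset of $\T^d\times(0,T)$, define the tilted cylinder
\[
Q_j(z):=\{(y,s):|s-t|<\tau_j,\ |y-x-(s-t)w_j(z)|<r_j\}.
\]
Call $z$ \emph{$j$-good} if $\fint_{Q_j(z)}G_{r_j}^p\le(cU_j)^p$, where $c>0$ is given by the next lemma.

\begin{lemma}\label{l:good}
If $c$ is small, independently of $M$ and $j$, and $z$ is $j$-good, then
\[
|v_\ell-w_j(z)|\le\tfrac14\min\{U_j,U_{j+1}\}\quad\text{on }Q_j(z),\qquad\text{for all }\ell\in[r_j/4,r_j].
\]
In particular $Q_{j+1}(z)\subset Q_j(z)$.
\end{lemma}

\begin{proof}
Drop the index $j$. Let $\Gamma(s)=x+(s-t)w(z)$ and $g(s)^p=\fint_{B_r(\Gamma(s))}G_r(\cdot,s)^p$. Over the interval $|s-t|<\tau$ we have $\int g/r\le2c$ and $\int g^2/r\le2c^2U$. For $|y|<r$ put $F(s)=v_\ell(\Gamma(s)+y,s)-w(z)$, and let $F_0$ be this function for $\ell=r$ and $y=0$. By \eqref{moll} and \eqref{point}, for almost every $s$,
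\[
|F'|\lesssim r^{-1}(g|F|+g^2),\qquad |F-F_0|\lesssim g .
\]
Since $F_0(t)=0$, Gr\"onwall's inequality gives $|F_0|\lesssim c^2U$. At some time we have $g\le cU$, and hence $|F|\lesssim cU$. Applying Gr\"onwall's inequality from that time gives $|F|\lesssim cU$ on the whole interval. Finally, the axes of $Q_{j+1}(z)$ and $Q_j(z)$ separate by at most $\tau_{j+1}U_{j+1}/4<r_{j+1}$, which gives the inclusion.
\end{proof}

Let $\cG_j$ be the set of points that are $i$-good for all $i\le j$, and let $\cG_\infty=\bigcap_j\cG_j$. If $z\in\cG_j$, the cylinders $Q_i(z)$ with $i\le j$ are nested. Hence on $Q_j(z)$
\begin{equation}\label{vel}
|w_j-w_i|\le\sum_{k=i}^{j-1}U_k\quad(i\le j),\qquad |w_j|\le \|w_0\|_\infty+\sum_{k<j}U_k .
\end{equation}
If the cylinders of two $j$-good points meet, their tilts differ by at most $U_j/2$, so each lies in a fixed dilate of the other. Therefore, for any set $Z$ of $j$-good points and any maximal disjoint subfamily $\{Q_j(z_k)\}_k$,
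\begin{equation}\label{vitali}
\Big|\bigcup_{z\in Z}Q_j(z)\Big|\lesssim\sum_k|Q_j(z_k)| .
\end{equation}

\subsection{The covering criterion}
Call a compact set $A$ \emph{thin} if, for all large $M$ and all $\sigma>0$, one can assign to each $z\in A\cap\cG_\infty$ an integer $j(z)\ge1/\sigma$ in such a way that
\begin{equation}\label{thin}
\sum_jr_j^{3h-1}\Big|\bigcup_{j(z)=j}Q_j(z)\Big|\le\sigma .
\end{equation}

\begin{proposition}\label{p:crit}
Assume \eqref{eps0}. Then $D$ does not charge any set whose compact subsets are all thin.
\end{proposition}

\begin{proof}
Let $A$ be compact and thin, and let $\varphi$ be a test function. We construct Lipschitz functions $0\le\chi^M\le1$, equal to $1$ near $A$ and with supports shrinking to $A$, such that $\langle D,\varphi\chi^M\rangle\to0$ as $M\to\infty$. This suffices. If $A=\spt D\cap\spt\varphi$, it gives $\langle D,\varphi\rangle=0$. If $D$ is a measure, it gives $\int_A\varphi\,dD=0$ for every $\varphi$, and we conclude by inner regularity.

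\emph{Step 1: stopping.} By \eqref{G} we have $\fint_{Q_j(z)}G^p_{r_j}\lesssim Mr_j^{h-d-1}$. So all points of $A$ lie in $\cG_{J(M)}$, for some $J(M)\to\infty$. For $z\in A\setminus\cG_\infty$, let $j(z)\ge J(M)$ be the last $j$ with $z\in\cG_j$. Then $z$ is not $(j+1)$-good and $Q_{j+1}(z)\subset Q_j(z)$, so
\[
|Q_j(z)|\lesssim U_j^{-p}\iint_{Q_j(z)}G_{r_{j+1}}^p .
\]
By \eqref{vitali} and \eqref{G}, the cylinders stopped at level $j$ have a union of measure $\lesssim U_j^{-p}r_j^{\theta p}$. On $A\cap\cG_\infty$, define $j(z)$ by \eqref{thin} with $\sigma=M^{-4}$. Let $N_j$ be the union of the $Q_j(z)$ over all $z\in A$ with $j(z)=j$. Since $U_j^{3-p}r_j^{\theta p-1}=M^{3-p}r_j^{\eps_0}$, we obtain
\begin{equation}\label{cost}
\sum_j\frac{U_j^3}{r_j}\big(|N_j|+U_j^{-p}r_j^{\theta p}\big)\lesssim M^{-1}+M^{3-p}.
\end{equation}
By \eqref{vel} and $h<\frac13$, the cylinders in $N_j$ have diameter $\lesssim(j+1)r_j^{2/3}$. So they shrink uniformly as $M\to\infty$.

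\emph{Step 2: cut-offs.} For $z\in A$ and $j=j(z)$, let $0\le\zeta_z\le1$ be a standard bump function adapted to $Q_j(z)$ and equal to $1$ near $z$. By Lemma \ref{l:good},
\[
|\nabla\zeta_z|\lesssim r_j^{-1},\qquad|(\partial_t+w_j\cdot\nabla)\zeta_z|\lesssim\tau_j^{-1}.
\]
Select finitely many $z$ such that the interiors of the sets $\{\zeta_z=1\}$ cover $A$. Let $\chi_j$ be the maximum of the selected $\zeta_z$ with $j(z)=j$, or zero if there are none. It obeys the same two bounds almost everywhere. Put
\[
\chi^M=1-\prod_j(1-\chi_j),\qquad \phi_j=\varphi\,\chi_j\prod_{i<j}(1-\chi_i),\qquad\text{so that}\quad\varphi\chi^M=\sum_j\phi_j .
\]
The function $\phi_j$ is supported in $N_j$, and $|\nabla\phi_j|\lesssim r_j^{-1}$. On $N_j$, \eqref{vel} gives
\[
|(\partial_t+w_j\cdot\nabla)\phi_j|\lesssim1+\sum_{k<j}U_k+\sum_{i\le j}\Big(\frac1{\tau_i}+\frac1{r_i}\sum_{k=i}^{j-1}U_k\Big)\lesssim\sum_{k\le j}\frac{U_k}{r_k}\lesssim\frac{U_j}{r_j}.
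\]

\emph{Step 3: conclusion.} Apply \eqref{test} to $\phi_j$ with $r=r_j$. Since $a^2+a^3\le2(1+a^p)$ for $a\ge0$,
\[
|\langle D,\phi_j\rangle|\lesssim\frac{U_j^3}{r_j}\iint_{N_j}\Big(\frac{G_{r_j}}{U_j}\Big)^2+\Big(\frac{G_{r_j}}{U_j}\Big)^3\lesssim\frac{U_j^3}{r_j}\big(|N_j|+U_j^{-p}r_j^{\theta p}\big).
\]
By \eqref{cost} and $p>3$, the sum over $j$ tends to zero as $M\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{t:E}}
Choose $0<\kappa'<\kappa$ with $\kappa'\ne1$ and $\theta>\theta^E_p(\kappa')$, and set $h=h(\kappa')$. Then \eqref{eps0} holds and $\mathcal H^{d+1-\kappa'}(A)=0$. Fix $M$, and cover $A$ by space--time balls of radii $\varrho_i$ with $\sum_i\varrho_i^{d+1-\kappa'}$ as small as we wish. Let $z\in\cG_\infty$ lie in the $i$-th ball.

If $h>0$, choose $j(z)=j$ with $r_j^{1-h}\simeq\varrho_i$. By \eqref{vel}, $|w_j(z)|\le C_M$. If $h<0$, choose $r_j\simeq\varrho_i$. Now $\tau_j\le r_j$, and $|w_j(z)|\lesssim U_j$ by \eqref{vel}. In both cases $Q_j(z)$ lies in the concentric ball of radius $C_M\varrho_i$, and $r_j^{3h-1}\simeq\varrho_i^{-\kappa'}$. The sum in \eqref{thin} is thus at most $C_M\sum_i\varrho_i^{d+1-\kappa'}$. So compact subsets of $A$ are thin, and Proposition \ref{p:crit} applies.\qed

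\subsection{Proof of Theorem \ref{t:L}}
Set $h=\frac{1-\kappa}3$, so that \eqref{eps0} is the assumption $\theta>\theta_p^L(\kappa)$. Let $z\in\cG_\infty$ lie in a Lagrangian cylinder with radius $r$, half-length $\tau=r^{1-h}$ and axis $X$. Choose $j(z)=j$ with $2r\le r_j<4r$.

At the time of $z$, the curve $X$ is within $r_j/2$ of the axis of $Q_j(z)$. By Lemma \ref{l:good}, its speed relative to that axis is at most $U_j/4$ as long as it stays in $Q_j(z)$. Hence it stays there for the whole duration of $Q_j(z)$, and
\[
Q_j(z)\subset\{(y,s):|s-t_0|<C\tau,\ |y-X(s)|<8r\}.
\]
Each cylinder of a cover therefore contributes $\lesssim r^{3h-1}\tau r^d=\tau r^{d-\kappa}$ to \eqref{thin}. So compact $\kappa$-null sets are thin.\qed

\begin{remark}\label{r:DI}
For $p<\infty$, Proposition \ref{p:crit} contains \cite[Theorem 2.10]{DI} on the torus. Put $h=\theta-\kappa/p$. The hypothesis there provides incompressible Lipschitz fields $V^\delta$ with $\|v-V^\delta\|_{L^p_{x,t}}\lesssim\delta^\theta$. Their flow carries the spatial $\delta$-neighbourhood of $\spt D$, during times $|s|<\delta^{1-h}$, through a set $\mathcal L$ of measure $\lesssim\delta^\kappa$. The condition $\theta>\theta^L_p(\kappa)$ becomes $\eps_0=3h-1+\kappa>0$.

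Take $\delta=r_j$ and $z=(x,t)\in\spt D\cap\cG_\infty$, and follow the trajectories of $V^\delta$ issuing from $B_{\delta/2}(x)$. If half of them stay in $Q_j(z)$, then $|Q_j(z)\cap\mathcal L|\gtrsim|Q_j(z)|$. Otherwise Lemma \ref{l:good} and incompressibility give $\fint_{Q_j(z)}|V^\delta-w_j|\gtrsim U_j$. Disjoint cylinders of either type have total measure $\lesssim\delta^\kappa$. By \eqref{vitali}, the sum in \eqref{thin} is $\lesssim\delta^{\eps_0}$.
\end{remark}

\section{Solutions with lower dimensional time dissipation}\label{s:constr}

It suffices to prove Theorem \ref{t:C} for $d=2$, since a planar solution extends trivially to $\T^d$. Fix $h\in[0,\frac13)$ and put $s_*=\frac{2h}{1-h}$.

Our approximations are exact solutions with finitely many jumps in time. We remove a jump by inserting fast shear waves, whose Reynolds stress steers the flow from one side of the jump to the other. Switching the waves on and off requires a force, which we then replace by many smaller jumps.

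\subsection{Steering by fast waves}
In this subsection $\delta>0$ is fixed, $\lambda$ is a large parameter and $\eta=\lambda^{-\delta}$. We write $X\lessapprox Y$ if $X\le C(\log\lambda)^CY$ for all $\lambda\ge C$. Here $C$ may depend on the fixed parameters, on the number of derivatives or iterations involved, and on the constants in the hypotheses, but on nothing else.

We work on the torus $\T^2_\mu=\R^2/(2\pi\mu\Z)^2$, with $2\le\mu\le\lambda^2$, for $t\in[0,1]$. For a function $F(x,t)$, or $F(x,\vartheta,t)$ with $\vartheta\in\R/2\pi\Z$, we write $F=O(b)$ if $\sup_t\|F(t)\|_{C^k}\lessapprox b$ for every $k$. Suppose that $\nabla u=O(\eta^3)$, and let $D_t=\partial_t+u\cdot\nabla$. After rescaling, Lemma \ref{l:basic} gives three rules:
\begin{itemize}
\item if $F=O(b)$, then $\cT F=O(b)$;
\item if $F=O(b)$, then $[D_t,\cT]F=O(\eta^3b)$;
\item if $F|_{t=0}=O(b)$ and $D_tF=O(b)$, then $F=O(b)$.
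\end{itemize}

\begin{proposition}\label{p:wave}
Fix $M>0$. Let $\lambda^{-M}\le b\le\eta^3$ and $\lambda^{-2}\le\eps\le\eta^3$, with $\mu/\eps\in\N$. Let $u$ be an unforced solution with $\nabla u=O(\eta^3)$, and let $\psi_0=O(\eta b^2)$ have zero mean. Let $\chi_1,\chi_2\in C_c^\infty((0,1);[0,1])$ have disjoint supports, with $c_j:=\int\chi_j^2\ge\frac14$. Then for large $\lambda$ there is a smooth solution $v$ with force $f$ such that
\begin{gather}
\psi_{v-u}|_{t=0}=\psi_0,\qquad\psi_{v-u}|_{t=1}=O(\eta^3b^2),\label{w1}\\
\|v-u\|_{k,1/\eps}\lessapprox b\quad\text{for every }k,\label{w2}\\
\|f(t)\|_\infty\lessapprox b\eps\,(|\chi_1'(t)|+|\chi_2'(t)|)+\lambda^{-M}.\label{w3}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: amplitudes.} Let $\xi_1=(1,0)$, $\xi_2=(1,1)$, and
\[
\cT_1=2\Delta^{-1}\partial_1\partial_2,\qquad\cT_2=\Delta^{-1}(\partial_2^2-\partial_1^2),\qquad\mathcal R=\Delta^{-1}\curl\dv .
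\]
Then $\cT_1^2+\cT_2^2$ is the identity on functions of zero mean, and $\mathcal R(g\,\xi_j^\perp\otimes\xi_j^\perp)=\frac12|\xi_j|^2\cT_jg$. Define $A_j>0$ by
\[
D_tA_j=0,\qquad A_j^2\big|_{t=0}=\frac4{c_j|\xi_j|^2}\,(b^2+\cT_j\psi_0).
\]
Since $\cT_j\psi_0=O(\eta b^2)$, this is well defined and $A_j=O(b)$.

\emph{Step 2: a two-scale system.} The unknowns are a mean stream function $\bar\psi(x,t)$, phases $\phi_j(x,t)$ with $\phi_j-\xi_j\cdot x$ periodic, and profiles $\Omega_j(x,\vartheta,t)$ and $\Psi_j(x,\vartheta,t)$. The profiles have zero average in $\vartheta$, and we denote this average by $\langle\cdot\rangle$. Set
\[
\bar w=\nabla^\perp\bar\psi,\qquad\bar\omega=\omega_u+\Delta\bar\psi,\qquad\cD_j=\nabla\phi_j\,\partial_\vartheta+\eps\nabla,\qquad W_j=\cD_j^\perp\Psi_j,
\]
\[
H_j=\eps^{-1}W_j\cdot\cD_j\Omega_j=\partial_\vartheta\Psi_j\,\nabla^\perp\phi_j\cdot\nabla\Omega_j+\partial_\vartheta\Omega_j\,\nabla^\perp\Psi_j\cdot\nabla\phi_j+\eps\nabla^\perp\Psi_j\cdot\nabla\Omega_j .
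\]
The last expression contains no negative power of $\eps$. Consider the system
\begin{align}
D_t\bar\psi&=2\Delta^{-1}\partial_i\partial_k(\bar\psi\,\partial_iu_k)-\mathcal R\Big(\bar w\otimes\bar w+\sum_j\chi_j^2\langle W_j\otimes W_j\rangle\Big),\label{S1}\\
D_t\phi_j&=-\bar w\cdot\nabla\phi_j,\label{S2}\\
D_t\Omega_j&=-\bar w\cdot\nabla\Omega_j-\eps W_j\cdot\nabla\bar\omega-\chi_j(H_j-\langle H_j\rangle),\label{S3}\\
\Psi_j&=|\nabla\phi_j|^{-2}\partial_\vartheta^{-2}\Big(\Omega_j-\eps(2\nabla\phi_j\cdot\nabla+\Delta\phi_j)\partial_\vartheta\Psi_j-\eps^2\Delta\Psi_j\Big),\label{S4}
\end{align}
with $\bar\psi=\psi_0$, $\phi_j=\xi_j\cdot x$ and $\Omega_j=-|\xi_j|^2A_j\cos\vartheta$ at $t=0$. Equation \eqref{S4} is a rewriting of $\cD_j\cdot\cD_j\Psi_j=\Omega_j$.

\emph{Step 3: approximate solution.} The system loses derivatives, but we need only finitely many Picard iterates. Let $\bar\psi^0,\phi^0_j,\Omega_j^0$ be the initial data transported by $u$, and let $\Psi_j^0=A_j\cos\vartheta$. Define the $(n+1)$-th iterate by evaluating the right-hand sides of \eqref{S1}--\eqref{S4} at the $n$-th, keeping the same initial data. This preserves the zero averages in $\vartheta$ and the zero mean of $\bar\psi$.

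We claim that for every $n$
\begin{equation}\label{it1}
\bar\psi^n=O(b^2),\qquad\nabla\phi_j^n=\xi_j+O(\eta^3),\qquad\Omega_j^n-\Omega_j^0,\ \Psi_j^n-\Psi_j^0=O(\eta^3b).
\end{equation}
For $n=0$ this follows from $D_t\nabla\phi^0_j=-(\nabla u)^T\nabla\phi_j^0$. If it holds for $n$, the right-hand sides of \eqref{S1}--\eqref{S4} are respectively $O(b^2)$, $O(b^2)$, $O(\eta^3b)$ and $\Psi_j^0+O(\eta^3b)$, because $b,\eps\le\eta^3$. So it holds for $n+1$.

Next we claim that
\begin{equation}\label{it2}
\begin{aligned}
\bar\psi^{n+1}-\bar\psi^n&=O(\eta^nb^2),&\qquad\phi_j^{n+1}-\phi_j^n&=O(\eta^{n+3}),\\
\Omega_j^{n+1}-\Omega_j^n&=O(\eta^{n+2}b),&\Psi_j^{n+1}-\Psi_j^n&=O(\eta^{n+1}b).
\end{aligned}
\end{equation}
The case $n=0$ was just shown. If \eqref{it2} holds for $n$, then between the iterates $n$ and $n+1$ the field $W_j$ changes by $O(\eta^{n+1}b)$ and $H_j$ by $O(\eta^{n+1}b^2)$. The right-hand sides of \eqref{S1}--\eqref{S4} therefore change respectively by
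\[
O(\eta^{n+1}b^2),\qquad O(\eta^nb^2),\qquad O(\eta^{n+3}b),\qquad O(\eta^{n+2}b).
\]
This gives \eqref{it2} for $n+1$.

We now fix a large $n$ and drop the index. Then \eqref{S1}--\eqref{S4} hold up to errors $O(\eta^{n-1})$.

\emph{Step 4: the velocity and its force.} For a profile $F$ with index $j$, write $F^\sharp(x,t)=F(x,\phi_j/\eps,t)$. This is periodic because $\mu/\eps\in\N$, and $\eps\nabla F^\sharp=(\cD_jF)^\sharp$. Define $v$ by
\[
\psi_{v-u}=\bar\psi+\sum_j\chi_j\,\eps^{-1}\Delta^{-1}\Omega_j^\sharp .
\]
Write $\approx$ for equality up to a term whose $\|\cdot\|_{k,1/\eps}$ norm is $\lessapprox\lambda^C\eta^n$ for every $k$, with $C$ independent of $n$. Such errors are stable under $\nabla$, under $\Delta^{-1}$ and under multiplication by $\eps^{-1}$, since $\mu,\eps^{-1}\le\lambda^2$. We choose $n$ so large that they are all $\lessapprox\lambda^{-M-2}\le b\eps$.

By \eqref{S4}, $\Delta(\eps\Psi_j^\sharp)\approx\eps^{-1}\Omega_j^\sharp$. Hence
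\begin{equation}\label{inv}
\eps^{-1}\Delta^{-1}\Omega_j^\sharp\approx\eps\Psi_j^\sharp-\eps\fint\Psi_j^\sharp,\qquad v\approx u+\bar w+\sum_j\chi_jW_j^\sharp .
\end{equation}
This proves \eqref{w2}.

Let $\bar D_t=D_t+\bar w\cdot\nabla$. We have $\omega_v=\bar\omega+\sum_j\chi_j\eps^{-1}\Omega_j^\sharp-m(t)$ for some function $m$ of time alone. Using $\chi_1\chi_2=0$ and \eqref{S2}, and then \eqref{S3},
\begin{align*}
\partial_t\omega_v+v\cdot\nabla\omega_v+m'
&\approx\bar D_t\bar\omega+\eps^{-1}\sum_j\Big(\chi_j'\Omega_j+\chi_j\bar D_t\Omega_j+\eps\chi_jW_j\cdot\nabla\bar\omega+\chi_j^2H_j\Big)^\sharp\\
&\approx\bar D_t\bar\omega+\eps^{-1}\sum_j\chi_j^2\langle H_j\rangle+\eps^{-1}\sum_j\chi_j'\Omega_j^\sharp .
\end{align*}
The components of $\cD_j$ are commuting derivations, so
\[
\cD_j^\perp\cdot\big(\cD_j\cdot(W_j\otimes W_j)\big)=W_j\cdot\cD_j(\cD_j\cdot\cD_j\Psi_j).
\]
Moreover $\langle\cD_jF\rangle=\eps\nabla\langle F\rangle$. With \eqref{S4}, these identities give $\eps^{-1}\langle H_j\rangle\approx\curl\dv\langle W_j\otimes W_j\rangle$. On the other hand, \eqref{lin} and \eqref{S1} give
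\[
\bar D_t\bar\omega\approx-\sum_j\chi_j^2\curl\dv\langle W_j\otimes W_j\rangle .
\]
These terms cancel. Applying $\Delta^{-1}$, which removes $m'$, we find $f\approx\sum_j\chi_j'\eps^{-1}\Delta^{-1}\Omega_j^\sharp$. Now \eqref{w3} follows from \eqref{inv}.

\emph{Step 5: the final value.} At $t=0$ and $t=1$ we have $\psi_{v-u}=\bar\psi$. By \eqref{it1}, for every iterate $W_j=-A_j\sin\vartheta\,\xi_j^\perp+O(\eta^3b)$. Thus \eqref{S1} yields
\[
D_t\bar\psi=-\sum_j\chi_j^2Z_j+O(\eta^3b^2),\qquad Z_j:=\tfrac14|\xi_j|^2\cT_j(A_j^2).
\]
We have $Z_j|_{t=0}=c_j^{-1}\cT_j^2\psi_0$, and $D_tZ_j=O(\eta^3b^2)$ by the commutator rule. So the function
\[
\bar\psi-\sum_jZ_j\int_t^1\chi_j^2
\]
vanishes at $t=0$, and its material derivative is $O(\eta^3b^2)$. Evaluating it at $t=1$ proves \eqref{w1}.
\end{proof}

\subsection{Resolving a jump}
We return to $\T^2$. A \emph{piecewise Euler flow} is a right-continuous velocity field which is a smooth unforced solution between finitely many jump times.

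\begin{definition}
A pair $(u^-,u^+)$ of velocity fields is an \emph{$(\alpha,L)$-jump of level $\lambda$} if
\[
\|\omega_{u^\pm}\|_{L,\lambda}\le\lambda^{1-h},\qquad\|\psi_{u^+-u^-}\|_\infty\le\lambda^{-1-h-\alpha}.
\]
If it occurs at time $t_0$, its \emph{window} is $[t_0,t_0+\tw(\lambda))$.
\end{definition}

\begin{proposition}\label{p:jump}
Let $s\in(s_*,1)$ and $\beta\in(1,2)$ satisfy $2h\beta<s(1-h)$. There are $\alpha\in(0,\beta-1)$, $L\in\N$ and $\lambda_0$ with the following property. Let $u^\pm$ be unforced solutions such that $(u^-(0),u^+(0))$ is an $(\alpha,L)$-jump of level $\lambda\ge\lambda_0$, and put $\Lambda=\lambda^\beta$. Then there is a piecewise Euler flow $V$, equal to $u^-$ before its first jump and to $u^+$ after its last, such that:
\begin{enumerate}
\item[(i)] $V$ has at most $\Lambda/\lambda$ jumps. They are $(\alpha,L)$-jumps of levels $\lambda_i\ge\Lambda\ge2\lambda$, their windows are disjoint and contained in $[0,\tw(\lambda))$, and $\sum_i\tw(\lambda_i)^s\le\frac12\tw(\lambda)^s$.
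\item[(ii)] $\|V-u^+\|_{1,\Lambda}\le\Lambda^{-h}(\log\lambda)^{-2}$ for $t\ge0$.
\item[(iii)] For each $k$ there is $\lambda_1(k)$ such that, if $\lambda\ge\lambda_1(k)$, then $\|\omega_V\|_{k,\Lambda}\le\Lambda^{1-h}$ between the first and the last jump.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\delta>0$ so small that $\alpha:=2h(\beta-1)+6\delta$ satisfies
\begin{equation}\label{par}
\alpha\beta+4\delta<s(1-h)(\beta-1).
\end{equation}
In particular $\alpha<\frac12$. Let $M=1+10/s$, and fix an integer $L\ge M/\delta$. Set
\[
\eta=\lambda^{-\delta},\qquad\mu=\lambda/\eta,\qquad\tau=\eta^3\lambda^{h-1},\qquad a=\eta\Lambda^{-h},\qquad N=\Lambda^\alpha .
\]
Then $\lambda^{-1-h-\alpha}=\eta\tau a^2$. By \eqref{par}, for large $\lambda$,
\begin{equation}\label{par2}
\lambda^{1-h}\le\eta\Lambda^{1-h},\qquad\frac\mu\Lambda\le\eta^3,\qquad N\tw(\Lambda)\ll\tau\ll\tw(\lambda),\qquad N\tw(\Lambda)^s\ll\tw(\lambda)^s .
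\end{equation}

\emph{Step 1: regularization.} Let $P_\mu$ be a smooth Fourier cut-off at frequency $\mu$. At $t=0$,
\begin{equation}\label{reg}
\|\psi_{u^\pm-P_\mu u^\pm}\|_\infty\lesssim\mu^{-L-2}\|\nabla^L\omega_{u^\pm}\|_\infty\lesssim\eta^L\le\lambda^{-M}.
\end{equation}
Let $u$ be the unforced solution with $u(0)=P_\mu u^+(0)$. On $[0,L\tau]$, Lemma \ref{l:basic}(c) gives
\[
\|\omega_{u^+}\|_{L,\lambda}+\|\omega_u\|_{L,\lambda}+\|\omega_u\|_{k,\mu}\lesssim\lambda^{1-h}
\]
for every $k$, once $\lambda$ is large in terms of $k$. Lemma \ref{l:stab} then gives
\begin{equation}\label{reg2}
\|\psi_{u-u^+}\|_\infty\lesssim\lambda^{-M}\quad\text{on }[0,L\tau].
\end{equation}
The function $\psi_0=P_\mu\psi_{u^-(0)-u^+(0)}$ satisfies $\|\psi_0\|_{k,\mu}\lesssim\eta\tau a^2$ for every $k$.

\emph{Step 2: steering.} Pass to the variables $\mu x$ and $t/\tau$. This multiplies velocities by $\mu\tau$, stream functions by $\mu^2\tau\ge1$ and forces by $\mu^2\tau^2$. In the new variables
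\[
\nabla u=O(\eta^3),\qquad\psi_0=O(\eta b^2),\qquad\text{where }b:=\mu\tau a=\eta^3(\lambda/\Lambda)^h\le\eta^3 .
\]
Take $\eps=\mu/\lceil\Lambda\rceil$. Apply Proposition \ref{p:wave} successively on $[m,m+1]$ for $m=0,\dots,L-1$, with $\eta^mb$ in place of $b$ and with a sufficiently large exponent in place of $M$. By \eqref{w1}, the final value of each round is an admissible initial value for the next.

By \eqref{par2}, we can choose each cut-off so that, in the original time variable, its derivative is supported in two intervals of length $N\tw(\Lambda)$ and is $\lesssim1/(N\tw(\Lambda))$. Let $I$ be the union of these $4L$ intervals. In the original variables we obtain a solution $v$ with force $f$ on $[0,L\tau]$, continuous and piecewise smooth in time, such that
\begin{gather}
v(0)=P_\mu u^-(0),\qquad\|\psi_{v-u}(L\tau)\|_\infty\lessapprox\lambda^{-M},\qquad\|v-u\|_{k,\Lambda}\lessapprox a,\label{v1}\\
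\|f(t)\|_\infty\lessapprox\frac{a}{\Lambda N\tw(\Lambda)}\mathbf 1_I(t)+\lambda^{-M}.\label{v2}
\end{gather}
In particular $\|\omega_v\|_{k,\Lambda}\lessapprox\eta\Lambda^{1-h}$ for every $k$.

\emph{Step 3: from the force to jumps.} Divide $[0,L\tau]$ into steps $[t_i,t_{i+1})$ of length between $\tw(\Lambda)$ and $2\tw(\Lambda)$. On each step let $V$ be the unforced solution with $V(t_i)=v(t_i)$. Let $V=u^-$ for $t<0$ and $V=u^+$ for $t\ge L\tau$. By Lemma \ref{l:basic}(c), on each step
\begin{equation}\label{V}
\|\omega_V\|_{k,\Lambda}\lessapprox\eta\Lambda^{1-h},
\end{equation}
which proves (iii).

Call a step \emph{active} if it meets $I$. There are at most $12LN$ active steps. By Lemma \ref{l:stab} and \eqref{v2},
\begin{equation}\label{Vv}
\|\psi_{V-v}\|_\infty\lessapprox\begin{cases}\eta\Lambda^{-1-h-\alpha}&\text{on an active step},\\ \lambda^{-M}&\text{on any other step}.\end{cases}
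\end{equation}
Give level $\Lambda$ to the jump at the end of each active step. Give level $\Lambda':=\lambda^{5/s}$ to all the other jumps, including the one at $t=0$. Note that $\Lambda'^{-1-h-\alpha}\ge\lambda^{-10/s}=\lambda^{1-M}$. Hence \eqref{Vv} gives the required bound on the stream functions; at the first and last jump we also use \eqref{reg}, \eqref{reg2} and \eqref{v1}. The bounds on the vorticities follow from \eqref{V} and from $\|\omega_{u^-}(0)\|_{L,\lambda},\|\omega_{u^+}(L\tau)\|_{L,\lambda}\le2\lambda^{1-h}$.

The number of jumps is at most $1+L\tau/\tw(\Lambda)\le\Lambda/\lambda\le\lambda$. The windows are disjoint and lie in $[0,\tw(\lambda))$. Since $\tw(\Lambda')^s\le\lambda^{-3}$, \eqref{par2} gives
\[
\sum_i\tw(\lambda_i)^s\le12LN\,\tw(\Lambda)^s+\lambda^{-2}\le\tfrac12\tw(\lambda)^s .
\]
This proves (i).

Finally, on $[0,L\tau)$ write $V-u^+=(V-v)+(v-u)+(u-u^+)$. The first and third terms have stream function $\lessapprox a/\Lambda$ and gradient $\lessapprox a\Lambda$, so by interpolation they are $\lessapprox a$. With \eqref{v1} we get $\|V-u^+\|_{1,\Lambda}\lessapprox\eta\Lambda^{-h}$, which proves (ii).
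\end{proof}

\subsection{Proof of Theorem \ref{t:C}}
Choose pairs $(s_m,\beta_m)$ as in Proposition \ref{p:jump}, with $s_m\downarrow s_*$ and $\beta_m\downarrow1$. Let $\alpha_m,L_m,\lambda_{0,m}$ be the corresponding constants. Choosing $\beta_{m+1}\le1+\alpha_m$ ensures $\alpha_{m+1}<\alpha_m$.

\emph{Step 1: iteration.} Let $v^0=(c\sin x_2,0)$ for $t<0$ and $v^0=0$ for $t\ge0$. For small $c>0$, this is a piecewise Euler flow with a single $(\alpha_1,L_1)$-jump of level $\lambda_{0,1}$. Given $v^n$, apply Proposition \ref{p:jump} in the window of each of its jumps to obtain $v^{n+1}$. Let $\mathcal J_n$ be the set of jumps of $v^n$. Their windows are disjoint and their levels are at least $2^n$.

We begin with $(s_1,\beta_1)$. We claim that after finitely many generations with $(s_m,\beta_m)$ we may pass to $(s_{m+1},\beta_{m+1})$. Let $k=L_{m+1}$. First wait for a generation $n$ in which all levels exceed $\lambda_{0,m+1}$ and the current threshold $\lambda_1(k)$. The finitely many pieces of $v^n$ have vorticity bounded in $C^k$ by some constant $H$. Then wait until all levels satisfy $\lambda^{1-h}\ge H$. At that stage, each side of a jump belongs either to a piece of $v^n$, or to a piece created later by an ancestor of the jump, to which Proposition \ref{p:jump}(iii) applies. In both cases $\|\omega\|_{k,\lambda}\le\lambda^{1-h}$. Since $\alpha_{m+1}<\alpha_m$, all jumps are now $(\alpha_{m+1},L_{m+1})$-jumps, as claimed. We run through all $m$ in this way.

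For a jump $J$, write $\lambda_J$ for its level, $\tw_J=\tw(\lambda_J)$, and $\Lambda_J$ for the value of $\Lambda$ used to resolve it. Then $\Lambda_J=\lambda_J^{1+o(1)}$ as the generation tends to infinity. The inequality in Proposition \ref{p:jump}(i) remains true when $s$ is increased. Hence
\begin{equation}\label{content}
\sum_{J\in\mathcal J_n}\tw_J^{\,s}\le C_s2^{-n}\qquad\text{for every }s>s_* .
\end{equation}

\emph{Step 2: convergence.} The difference $v^{n+1}-v^n$ vanishes outside the windows of $\mathcal J_n$. On the window of $J$, Proposition \ref{p:jump}(ii) gives
\begin{equation}\label{inc}
\|v^{n+1}-v^n\|_{C^\theta_x}\lesssim\Lambda_J^{\theta-h}(n+1)^{-2}\qquad(0\le\theta\le1).
\end{equation}
Thus $v^n$ converges in $C^h_x$, uniformly in time, to some $v$.

The error of $v^n$ in the weak formulation of \eqref{E} is bounded by a constant times $\sum_{J\in\mathcal J_n}\lambda_J^{-1}$. This tends to zero by \eqref{content} with $s<1$. So $v$ is a weakly continuous weak solution. Its range is precompact in $C^0(\T^2)$, so $v$ is continuous. For $h>0$, a solution in $L^\infty_tC^h_x$ belongs to $C^h_{x,t}$ \cite{Is13,CD}. Outside the initial window $v=v^0$, which gives (i) after translating and rescaling time.

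Let $h\le\theta<h+\frac{1-3h}p$. Since $(1-h)(1-s_*)=1-3h$, we can choose $s>s_*$ with $(\theta-h)p<(1-h)(1-s)$. By \eqref{inc} and \eqref{content},
\[
\|v^{n+1}-v^n\|^p_{L^p_tC^\theta_x}\lesssim\sum_{J\in\mathcal J_n}\tw_J\Lambda_J^{(\theta-h)p}\lesssim\sum_{J\in\mathcal J_n}\tw_J^{\,s}\lesssim2^{-n}.
\]
This proves (iii).

\emph{Step 3: the singular times.} Let $\Sigma$ be the intersection over $n$ of the unions of the closed windows of $\mathcal J_n$. Near any time outside $\Sigma$ we have $v=v^n$ for large $n$, so $v$ is smooth there.

For small $r$, the set $\Sigma$ is covered by the closed windows of length at most $r$ whose parent window is longer than $r$. For any $s>s_*$ and $\sigma>0$, their number is at most
\[
\sum_{\tw_J>r}\frac{\Lambda_J}{\lambda_J}\lesssim r^{-s-\sigma}\sum_J\tw_J^{\,s}\lesssim r^{-s-\sigma}.
\]
Hence $\overline{\dim}_{\mathcal M}\Sigma\le s_*$.

Conversely, $D\ne0$ and $\spt D\subset\T^d\times\Sigma$. We have $h(1-s_*)=h$ for the function in \eqref{thetaE}, which is strictly decreasing. So Theorem \ref{t:E} with $p=4$, together with (iii), excludes any codimension larger than $1-s_*$. Therefore
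\begin{equation}\label{dimD}
d+s_*\le\dim_{\mathcal H}\spt D\le d+\dim_{\mathcal H}\Sigma\le d+s_*,
\end{equation}
which proves (ii).\qed

\section{Optimality and vanishing viscosity}

\subsection{Proof of Corollary \ref{c:sharp}}
For (a), apply Theorem \ref{t:C} with $h=h(\kappa)$. Then $\frac{2h}{1-h}=1-\kappa$ and $h+\frac{1-3h}p=\theta^E_p(\kappa)$, and the dimension is given by \eqref{dimD}.

For (b), let $\bar h=\frac{1-\kappa}3$, so that $\theta^L_p(\kappa)=\bar h+\frac{1-3\bar h}p$. Apply Theorem \ref{t:C} with $h\in(0,\bar h)$ so close to $\bar h$ that $\theta<h+\frac{1-3h}p$.

The set $\Sigma$ is covered by $r^{-2h-o(1)}$ intervals of length $r^{1-h}\le r^{1-\bar h}$. Since $\|\nabla v_r\|_\infty\lesssim r^{h-1}$, the flow of $v_r$ is uniformly bi-Lipschitz on each of them. So each of the corresponding slabs is covered by $\lesssim r^{-d}$ Lagrangian cylinders of radius $r$. This cover has $\sum_i\tau_ir_i^{d-\kappa}\le r^{2\bar h-2h-o(1)}\to0$, so $\spt D$ is $\kappa$-null.

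For the hypothesis of \cite{DI}, recalled in Remark \ref{r:DI}, take $V^\delta=v_\delta$. The time scale there is $\delta^{1-\theta+\kappa/p}\le\delta^{1-\bar h}$. Hence the set $\mathcal L$ lies in the product of $\T^d$ with the $\delta^{1-\bar h}$-neighbourhood of $\Sigma$. Since $\overline{\dim}_{\mathcal M}\Sigma<\frac{2\bar h}{1-\bar h}$, its measure is $\lesssim\delta^{1-3\bar h}=\delta^\kappa$.\qed

\subsection{Proof of Corollary \ref{c:visc}}
Suppose that a subsequence is bounded in $L^p_tB^\theta_{p,\infty}$. Since $p>3$, the Aubin--Lions--Simon lemma gives a further subsequence converging in $L^3_{x,t}$ to a solution $v\in L^p_tB^\theta_{p,\infty}$ of \eqref{E}. Passing to the limit in the viscous energy balance gives $D=\mathcal E$ in $\T^d\times(0,T)$. Thus $D(A)>0$, contradicting Theorem \ref{t:E}.\qed

\end{document}
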